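\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\XX}{\mathbb X}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\FF}{\mathcal F}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\hd}[1]{\medskip\noindent{\em #1.}}
\begin{document}
\pagestyle{plain}
\title{Uniform K-stability and asymptotic Chow-stability in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly K-stable polarized manifold over an algebraically closed field of any characteristic is asymptotically Chow-stable, and that uniform K-stability is Zariski open in families over $\mathbb Z$. Hence bounded families of such manifolds have quasi-projective moduli over $\mathbb Z$, and uniform K-stability over $\mathbb C$ is detected by reduction modulo primes.
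\end{abstract}
\maketitle

\section{Introduction}

By a {\it polarized manifold} $(X,L)$ we mean a smooth connected projective variety $X$ of dimension $n\ge2$, over an algebraically closed field $\Bbbk$ of any characteristic, with an ample line bundle $L$. A {\it family} is a smooth projective morphism with a relatively ample line bundle, over a scheme $S$ of finite type over $\mathbb Z$, whose geometric fibers are polarized manifolds. Every polarized manifold is a geometric fiber of a family. Section 3 attaches to $(X,L)$ real numbers $\sigma$ and $\sigma_m$. Uniform K-stability means $\sigma>0$, while $\sigma_m>0$ implies Chow-stability of $(X,L^{\otimes m})$.

\stm{Main Theorem} {\em For every family, the following hold.

{\rm(1)} For each $\varepsilon>0$ there is $m_0$ such that $\sigma_m(s)\ge\sigma(s)-\varepsilon$ for all $s\in S$ and $m\ge m_0$. Moreover $\sigma(s)=\liminf_m\sigma_m(s)$.

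{\rm(2)} The function $\sigma$ is Zariski lower semicontinuous on $S$.

\noindent In particular, uniform K-stability implies asymptotic Chow-stability in every characteristic, and it is an open condition on $S$.}

\stm{Corollary A} {\em Uniformly K-stable manifolds form an open substack of the stack of polarized manifolds over $\mathbb Z$. Each quasi-compact open part of it is separated, has finite stabilizers, and has a coarse moduli scheme which is quasi-projective over $\mathbb Z$.}

\stm{Corollary B} {\em Let a complex polarized manifold $(X,L)$ be the geometric generic fiber of a family with $S$ integral. The following are equivalent: $(X,L)$ is uniformly K-stable; some geometric fiber over a closed point is so; all geometric fibers over a dense open set are so.}

\medskip
By \cite{BDL} and \cite{Tr}, these conditions say that $\operatorname{Aut}(X,L)$ is finite and $c_1(L)$ contains a K\"ahler metric of constant scalar curvature. For example, a K\"ahler-Einstein Fano manifold over a number field, with finite automorphism group, has uniformly K-stable and asymptotically Chow-stable reduction at almost all primes.

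Mabuchi and Nitta \cite{MN} deduced asymptotic Chow-stability over $\mathbb C$ from strong K-stability, a condition on sequences of test configurations of growing exponent. Over $\mathbb C$, the implication from uniform K-stability now follows analytically from Donaldson \cite{D} and Trusiani \cite{Tr}; the latter builds on \cite{BJ2}. Algebraic proofs of Chow-stability exist for curves \cite{Mu}, surfaces of general type \cite{G} and K3 surfaces \cite{Li}. In characteristic zero, see \cite{V} for quasi-projective moduli and \cite{BL} for openness in the Fano case. The point here is to treat arbitrary polarizations in positive and mixed characteristic, where neither analysis nor resolution of singularities is available. We do not treat stability relative to a torus, and $m_0$ is not effective.

Section 5 refines the Frobenius proof of Lech's inequality (cf.~\cite{MS} for the link with stability). Proposition 4.3 is a characteristic-free relative of Trusiani's regularization of entropy. We also borrow Demailly's approximation by multiplier ideals, Kiselman's attenuation of singularities, and the use of ultraproducts in \cite{dFM}.

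\section{Test configurations}

For the material in this section, see \cite{BHJ} and \cite{BJ}; our potentials are the negatives of theirs. Line bundles are written additively, and $C_n$ denotes constants depending only on $n$. Put
$$V=L^n,\qquad K=K_X,\qquad \bar S=-nKL^{n-1}/V,\qquad \XX=X\times\mathbb A^1_t .$$
Let $X^{\rm an}$ be the compact space of real semivaluations on $X$ trivial on $\Bbbk$. We extend them to $\XX$ by $v(\sum t^as_a)=\min(a+v(s_a))$. A {\it flag ideal} is a $\mathbb G_m$-invariant ideal on $\XX$ which contains a power of $t$ and is not contained in $(t)$.

\hd{Definition $2.1$} A {\it potential of level $\ell$} is a function $\phi(v)=v(\mathfrak a)/\ell$ on $X^{\rm an}$, where $\mathfrak a$ is a flag ideal and $\mathfrak a\otimes\ell L$ is globally generated.

\medskip
Potentials are continuous and closed under rational convex combinations. Let $\mathcal X\to X\times\mathbb P^1$ be the normalized blow-up of $\mathfrak a$, with $\mathfrak a\OO_{\mathcal X}=\OO(-E)$, and put $\mathcal L=L-E/\ell$. Up to pull-back and twist by the central fiber, every normal ample test configuration has this form. Write $\mathcal X_0=\sum b_iE_i$, and let $\Sigma_\phi$ be the set of the valuations $v_i=\ord_{E_i}/b_i$. Their log discrepancies are $A(v_i)=(1+\ord_{E_i}K_{\mathcal X/X\times\mathbb P^1})/b_i-1\ge0$. Let $\MA(\phi)$ be the probability measure with mass $b_i\mathcal L^nE_i/V$ at $v_i$. For a line bundle $N$ on $X$, put
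$$J(\phi)=-\frac{\mathcal L^{n+1}}{(n+1)V},\qquad J_N(\phi)=-\frac{\mathcal L^nN}{V},\qquad \Ent(\phi)=\int A\,\MA(\phi).$$
The non-Archimedean Mabuchi functional is $M=\Ent-J_K-\bar SJ$. The functional $J$ is increasing, its derivative is $\MA$, and
$$(n+1)J(\phi)=J_L(\phi)+\textstyle\int\phi\,\MA(\phi).\leqno{(2.1)}$$
If $cL\pm N$ are nef, then $|J_N|\le(n+1)cJ$. Now put
$$\delta(\phi,\phi')=J(\phi')-J(\phi)-\textstyle\int(\phi'-\phi)\MA(\phi),$$
so that $\delta(0,\phi)=J(\phi)$. The following consequences of the Hodge index theorem hold in any characteristic (\cite{BJ}, Section 3).

\smallskip
(a) $\delta\ge0$, and $\delta$ is symmetric and satisfies the triangle inequality up to a factor $C_n$. Also $\delta(\phi,\phi+\kappa(\phi'-\phi))\le C_n\kappa^2\delta(\phi,\phi')$ for $0\le\kappa\le1$. If $\phi'\le\phi$, then $\delta(\phi,\phi')\le n(J(\phi)-J(\phi'))$.

(b) On potentials $\phi,\chi$ with $J\le C$, the quantities $J(\phi)$, $J_N(\phi)$ and $\int\chi\,\MA(\phi)$ are uniformly continuous in $\phi$ for $\delta$. The modulus of continuity depends only on $n$, $C$ and a number $c$ with $cL\pm N$ ample.

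\smallskip
Since $J$ is increasing, we have
$$\delta(\phi,\psi)\le\delta(\phi,\chi)+\textstyle\int(\chi-\psi)\MA(\phi)\qquad\text{if }\psi\le\chi.\leqno{(2.2)}$$
Next, $\int(\psi-\chi)(\MA(\psi')-\MA(\psi))=\delta(\psi',\chi)-\delta(\psi,\chi)-\delta(\psi',\psi)$. Taking $\chi=\psi+\kappa(\phi-\psi)$ with $0<\kappa\le1$, we get from (a)
$$\Big|\int(\psi-\phi)(\MA(\psi')-\MA(\psi))\Big|\le C_n\big(\kappa\,\delta(\psi,\phi)+\kappa^{-1}\delta(\psi,\psi')\big).\leqno{(2.3)}$$

\section{Chow-stability and uniform K-stability}

Let $mL$ be very ample. Take a basis $(s_\alpha)$ of $H^0(mL)$ and integers $a_\alpha$ with minimum $0$ and mean $\bar a$. The sections $t^{a_\alpha}s_\alpha$ generate a flag ideal $\mathcal I$, with potential $u=v(\mathcal I)/m$. By \cite{Mu}, 2.9--2.11, the number $(n+1)Vm^{n+1}J(u)$ is the least weight of a monomial in the Chow form of $X$. Further, $(X,mL)$ is Chow-stable if and only if
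$$\Ch:=\bar a-mJ(u)$$
is positive for all bases and all nonzero weights.

\hd{Definition $3.1$} (1) Put $\sigma=\inf M(\phi)/J(\phi)$, over potentials with $J(\phi)>0$. We call $(X,L)$ {\it uniformly K-stable} if $\sigma>0$ (cf.~\cite{BHJ}).

(2) Put $\sigma_m=\inf2\Ch/J(u)$, over weighted bases of $H^0(mL)$ with $J(u)>0$.

\medskip
The number $\sigma$ is finite because $\Ent\ge0$. If $J(u)=0$, then $\Ch=\bar a$. Hence $\sigma_m>0$ implies Chow-stability.

\hd{Remark $3.2$} (1) We have $\liminf\sigma_m\le\sigma$. Indeed, a base change $t\mapsto t^d$ multiplies $M$ and $J$ by $d$, and for suitable $d$ makes $\mathcal X_0$ reduced. Then $M(\phi)$ is the Donaldson-Futaki invariant \cite{BHJ}. This is the limit of $2\Ch$ for the weights induced on $H^0(mL)$, as $m\to\infty$ through sufficiently divisible integers.

(2) Extending the algebraically closed ground field changes neither $\sigma$ nor $\sigma_m$, as one sees by spreading out and specializing.

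(3) In a family, $\sigma_m$ does not increase under specialization, for $m$ large. Indeed, weighted flags specialize, the least weight in the Chow form can only go up, and $\Ch/J(u)=\bar a/J(u)-m$.

\section{Test ideals and Jacobians}

In characteristic $p>0$, let $q$ be a power of $p$, let $F$ be the $q$-th power Frobenius of $\XX$, and let $\Tr:F_*\omega_\XX\to\omega_\XX$ be the trace. The bundle $F_*\OO$ has rank $\rho=q^{n+1}$ and dual $F_*\OO((1-q)K)$.

Fix a very ample $H$, and fix $c_0$ such that $c_0L-nH$ and $c_0L-K-nH$ are ample and $cL$ separates $2$-jets for all $c\ge c_0$. These choices are uniform in a family. By Serre vanishing and Castelnuovo-Mumford regularity, for fixed $N$ and $q\gg0$,
$$F_*\OO(N+qc_0L)\ \text{ and }\ F_*\OO(N+q(c_0L-K))\ \text{ are globally generated.}\leqno{(4.1)}$$

The test ideal $\tau(\mathfrak a^c)$ is the smallest ideal $\tau$ with $\mathfrak a^{\lceil cq\rceil}\subset\tau^{[q]}$ for $q\gg0$. Equivalently, $\tau\,\omega_\XX=\Tr(\mathfrak a^{\lceil cq\rceil}\omega_\XX)$ for $q\gg0$ (see \cite{BMS}). In characteristic zero, $\tau(\mathfrak a^c)$ denotes the multiplier ideal; it reduces to the test ideal modulo large primes \cite{HY}. Write $\tau(\mathfrak a^{c-})$ for $\tau(\mathfrak a^{c-\varepsilon})$ with $\varepsilon>0$ sufficiently small.

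Let $\Phi=c\,v(\mathfrak a)$ be $\beta$ times a potential, with $\beta$ a positive integer. Put
$$T\Phi=v(\tau(\mathfrak a^{c-})).$$
This depends only on $\Phi$, and $0\le T\Phi\le\Phi$. For $\ell\ge\beta+c_0$, the function $T\Phi/\ell$ is a potential of level $\ell$. This is the global generation theorem (\cite{Mus}, \cite{La}); in characteristic $p$ it follows as (4.1) does.

Sections $x_0,\dots,x_n\in H^0(B)[t]$ have a Jacobian
$$\Delta=x_0^{n+1}\,d(x_1/x_0)\wedge\dots\wedge d(x_n/x_0)\in H^0(R)[t],\qquad R=K+(n+1)B,$$
where $d$ acts along $X$. It is multilinear in the $x_i$, and it is multiplied by $s^{n+1}$ when all $x_i$ are multiplied by $s$.

\hd{Definition $4.1$} A {\it system} is a finite-dimensional $\mathbb G_m$-invariant subspace $\VV\subset H^0(B)[t]$, with $B=bL$, which separates $2$-jets on every fiber $t\ne0$ and $1$-jets at a general point of the fiber $t=0$. Let $\phi_\VV(v)$ and $j_\VV(v)$ be the least values of $v$ on $\VV$ and on the Jacobians of members of $\VV$, respectively. Put
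$$f_\VV=(n+1)\phi_\VV-j_\VV.$$

Then $\phi_\VV/b$ is a potential, and so is $j_\VV/c$ if $cL-R$ is very ample. Products of systems satisfy $f_{\VV\VV'}\ge\max(f_\VV,f_{\VV'})$, and $f_\VV=0$ for $\VV=H^0(c_0L)$.

In characteristic $p$, if $\Delta\ne0$, the $x_i/x_0$ and $t$ form a $p$-basis. So a section $g$ of $qN$ has a unique expansion with rational coefficients $g_{ab}$, and
$$g=\sum x^at^bg_{ab}^q,\qquad g_{ab}\,\Delta=\Tr(g\,x^{a'}t^{b'}\Delta).\leqno{(4.2)}$$
Here $0\le b<q$, and $a\in[0,q)^{n+1}$ has $|a|=qe_a$ with $e_a$ an integer. Also $a_i'=q-1-a_i$ and $b'=q-1-b$. There are $\rho$ terms. We have $0\le e_a\le n$, and the mean of $e_a$ is $(n+1)(1-1/q)/2$. The second formula shows that $g_{ab}\Delta$ is regular.

\stm{Lemma 4.2} {\em {\rm(1)} $T(\Phi+(n+1)\phi_\VV)\le\Phi+j_\VV$.

{\rm(2)} If $\psi$ has level $\ell$ and $\Phi=(n+1)\ell\psi$, then $\Phi-T\Phi\ge A$ on $\Sigma_\psi$.

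{\rm(3)} For every $\Phi$ there is a system $\VV$ with $\Phi-T\Phi\le f_\VV+n+2$.}

\hd{Proof} Parts (1) and (2) bound $T$ from above, so in characteristic zero they follow by reduction modulo a large prime. We prove them in characteristic $p$.

(1) (Cf.~\cite{ELSV}.) By continuity we may assume that $v$ is a valuation. Write $\Phi=v(\mathfrak a)/r$. Choose $x_i\in\VV$ with $v(x_i)=\phi_\VV(v)$ and $v(\Delta)=j_\VV(v)$. Choose $g\in\mathfrak a^{\lfloor(q-1)/r\rfloor}$ with $v(g)\le q\Phi(v)$. The monomial $x^{a'}x_0^{qe_a}$ has degree $(n+1)(q-1)$. So for $q\gg0$, (4.2) puts each $g_{ab}\Delta x_0^{e_a}$ in the ideal defining the left-hand side. Some term of the expansion has value at most $v(g)$, and for it $v(g_{ab}x_0^{e_a})\le\Phi(v)$.

(2) Let $\pi:\mathcal X\to\XX$ be the normalized blow-up of the ideal $\mathfrak a$ of $\psi$. The images of the iterated traces stabilize to a subsheaf $\mathcal S\subset\omega_{\mathcal X}$, equal to $\omega_{\mathcal X}$ on the smooth locus (see \cite{BS}). Apply relative Serre vanishing to the kernel of the $p$-th power trace on $\mathcal S$. For $k\gg0$ and all $q$, we get
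$$\pi_*\mathcal S(-kE)=\Tr\big(\pi_*\mathcal S(-qkE)\big).$$
By finite generation over the Rees algebra, $\pi_*\mathcal S(-qkE)\subset\mathfrak a^{qk-c}\omega_\XX$ for a constant $c$. Hence $\pi_*\mathcal S(-kE)\subset\tau(\mathfrak a^{k-})\omega_\XX$. As $\mathcal S(-kE)$ is $\pi$-generated for $k\gg0$, this gives
$$v_i(\tau(\mathfrak a^{k-}))\le kv_i(\mathfrak a)-\ord_{E_i}K_{\mathcal X/\XX}/b_i\le kv_i(\mathfrak a)-A(v_i).$$
Skoda's theorem \cite{HT} says $\tau(\mathfrak a^{k-})=\mathfrak a^{k-n-1}\tau(\mathfrak a^{(n+1)-})$, and (2) follows.

(3) The $f_\VV$ form a directed family of continuous functions on a compact space. So it suffices to show $\Phi-T\Phi\le\sup_\VV f_\VV+n+1$ at each point $v$.

Let $\Omega$ generate $\omega_X$ at the center of $v$. For $h=(h_1,\dots,h_n)$ with $dh=dh_1\wedge\dots\wedge dh_n\neq0$, put $A_h=\sum v(h_i)-v(dh/\Omega)$. Suppose first that $v$ is a valuation, and let $A'=\sup_hA_h\ge0$. By multilinearity of $d\log$, this supremum is computed by functions $h_i=s_i/s_0$, where $s_i\in H^0(bL)$ and $v(s_0)=0$. For a large integer $a$, consider the span of $t^aH^0(bL)$ and the $t^{a-\lfloor v(h_i)\rfloor}s_i$. Divide it by a power of $t$ and multiply it by $H^0(c_0L)$. This gives a system with $f_\VV(v)\ge A_h-n$. So $\sup f_\VV(v)\ge A'-n$.

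If $v$ is not a valuation, take $h$ \'etale at the generic point of the support of $v$, with $v(h_1)=\infty$. The same construction, with $\lfloor v(h_1)\rfloor$ replaced by any large integer, gives $\sup f_\VV(v)=\infty$. It therefore remains to prove $\Phi-T\Phi\le A'+1$ at a valuation with $A'<\infty$.

In characteristic zero, resolve the coefficient ideals of $\mathfrak a$, and let $v'\le v$ be the monomial retraction of $v$ on the resolution \cite{JM}. Then $\Phi(v')=\Phi(v)$, and $A(v')\le A_h$ for local coordinates $h$ on the resolution. So $T\Phi(v)\ge T\Phi(v')\ge\Phi(v)-A'-1$.

In characteristic $p$, choose $h$ with $A_h\ge A'-\gamma$, and put $\vartheta_i=h_i\partial/\partial h_i$. Replacing $h_i$ by $g$ in the definition of $A'$ shows that $v(\vartheta_ig)\ge v(g)-\gamma$ for every rational function $g$. Put $\omega_0=dh/\prod h_i$. The $p$-th power trace of $X$ sends $g\omega_0$ to $g_0\omega_0$, where $g_0^p=\prod_i(1-\vartheta_i^{p-1})g$. Thus $v(g_0)+n\gamma\ge(v(g)+n\gamma)/p$. Iterate this and use $v(\Omega/\omega_0)=A_h$ to obtain
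$$v(\Tr(g\Omega)/\Omega)\ge v(g)/q-A'-n\gamma .$$
The trace of $t^adt$ is $t^{(a+1)/q-1}dt$ or zero. Letting $\gamma\to0$ gives the claim. \qed

\stm{Proposition 4.3} {\em Let $(\psi_k)$ be a $\delta$-Cauchy sequence of potentials, and put $\mu(\chi)=\lim\int\chi\,\MA(\psi_k)$. Suppose that $\Theta\ge1$ and $\mu(f_\VV)\le\Theta$ for every system $\VV$. Then, along a subsequence, there are potentials $\psi'_k$ with $\delta(\psi_k,\psi_k')\to0$ and $\Ent(\psi'_k)\le\Theta+C_n\sqrt\Theta$.}

\hd{Proof} Let $\Theta_0=\sup\mu(f_\VV)$, and fix $\VV$ with $\mu(f_\VV)\ge\Theta_0-1$. By Lemma 4.2\,(3),
$$\mu(\Phi-T\Phi)\le\Theta_0+n+2\qquad\text{for every }\Phi.\leqno{(4.3)}$$
Fix $c\ge(n+1)b+c_0$ with $cL-R$ very ample. Take a large integer $\beta$, put $\ell=\beta+c$, and then take $k$ large. All potentials below have $J$ bounded independently of $\beta$ and $k$. So by (b) we may replace $\mu$ by $\MA(\psi_k)$ in each estimate, at a cost of $1$.

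Put $\Phi=\beta\psi_k+(n+1)\phi_\VV$, $\psi=T\Phi/\ell$ and $\chi=(\beta\psi_k+j_\VV)/\ell$. Then $\psi\le\chi$ by Lemma 4.2\,(1), and
$$\ell\,\mu(\chi-\psi)=\mu(\Phi-T\Phi)-\mu(f_\VV)\le n+3.$$
By (a), $\delta(\psi_k,\chi)=O(\ell^{-2})$. Hence (2.2) gives, for large $\beta$,
$$\delta(\psi_k,\psi)\le C_n/\ell.\leqno{(4.4)}$$

Next put $\Phi'=(n+1)\ell\psi$, $\ell'=(n+1)\ell+c_0$ and $\phi=T\Phi'/\ell'$. Let
$$g=\Phi'-T\Phi'=\ell'(\psi-\phi)-c_0\psi\ge0.$$
By (4.3), $\int g\,\MA(\psi_k)\le\Theta+n+3$. Since $\delta(\psi,\Phi'/\ell')=O(\ell^{-2})$, we get $\delta(\psi,\phi)\le C_n\Theta/\ell$ from (2.2), (4.4) and (a). Now (2.3), with $\kappa=\Theta^{-1/2}$, yields
$$\Big|\int\ell'(\psi-\phi)(\MA(\psi)-\MA(\psi_k))\Big|\le C_n\sqrt\Theta .$$
The corresponding integral of $c_0\psi$ tends to $0$ as $\beta\to\infty$, by (b). Finally $\Ent(\psi)\le\int g\,\MA(\psi)$ by Lemma 4.2\,(2). So we may take $\psi'_k=\psi$, with $\beta\to\infty$. \qed

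\section{Frobenius estimates}

In this section $\Bbbk$ has characteristic $p>0$. Let $u=v(\mathcal I)/m$ be as in Section 3, and put $\Sigma=\Sigma_u$. For $g:\Sigma\to\mathbb R$, define
$$\FF(N,g)=\{s\in H^0(N)[t]\,;\ v(s)\ge g(v)\text{ for all }v\in\Sigma\}.$$
Let $W(N,g)$ be its codimension multiplied by $n!/V$, and put $h(N)=n!\,h^0(N)/V$. Since $t^{a_\alpha}s_\alpha\in\FF(mL,mu)$, Riemann-Roch gives
$$W(mL,mu)\le\big(m^n+\tfrac12\bar Sm^{n-1}+O(m^{n-2})\big)\big(mJ(u)+\Ch\big).\leqno{(5.1)}$$
Clearly $W$ increases with $g$, and $W(N,g+1)\le W(N,g)+h(N)$. It also increases when a globally generated bundle is added to $N$: multiply by a section which is nonzero at the centers of $\Sigma$.

\stm{Lemma 5.1} {\em {\rm(1)} $W(N,g)$ differs from a convex function of $g$ by a quantity between $0$ and $h(N)$.

{\rm(2)} For a potential $\phi$ and $\kappa\ge0$,
$$\liminf_{k\to\infty}k^{-n-1}W\big(kL,\,k(u+\kappa(u-\phi))\big)\ge J(u)+\kappa\textstyle\int(u-\phi)\MA(u).$$}

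\hd{Proof} (1) On $H^0(N)$ put $d_g(s)=\max(0,\max_\Sigma(g(v)-v(s)))$, which is convex in $g$. The minimum of $\sum d_g(e_\alpha)$ over bases is attained at any basis adapted to the filtration by $d_g$. Two filtrations have a common adapted basis, so this minimum is convex in $g$. For an adapted basis, the codimension of $\FF(N,g)$ is $\sum\lceil d_g(e_\alpha)\rceil$.

(2) By Riemann-Roch on $\mathcal X$, we have $\limsup k^{-n-1}W(kL,k\chi)\le J(\chi)$ for every potential $\chi$, and the limit is $J(u)$ for $\chi=u$. Apply this to $u+\kappa(u-\phi)$ with $\kappa<0$ small, and use (1). \qed

\stm{Lemma 5.2} {\em For every integer $j>c_0$ we have $W(jL,ju)\ge(j-c_0)^{n+1}J(u)$. Let $k>2n+2$, $\beta=k^2$ and $m'=m-\beta-2c_0>0$. Put
$$\theta=\frac{2(T(k\beta u)+1)}{k-2n-2},\qquad\lambda=\frac{k}{k-1}\cdot\frac\theta2 .$$
Then
$$W(mL,mu)\ge(m-c_0)^{n+1}J(u)+\frac{W(m'L,mu-\lambda)-W(m'L,(m-\beta)u)}{2k}.$$}

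\hd{Proof} Let $q$ be large. For $v\in\Sigma$ and a local section $g$ of $F_*\OO$, let $v^F(g)$ be the least value of the coordinates of $g$ in a local frame. Then $v(g)\ge qv^F(g)$. Hence the space
$$\mathcal G_j=\{g\in H^0(q(j-c_0)L)[t]\,;\ v^F(g)\ge ju(v)\text{ for all }v\in\Sigma\}$$
lies in $\FF(q(j-c_0)L,qju)$. By (4.1), some map $F_*\OO\to\OO(c_0L)^{\oplus\rho}$ is an isomorphism at the centers of $\Sigma$. So the codimension of $\mathcal G_j$ is at most $\rho$ times that of $\FF(jL,ju)$. Letting $q\to\infty$ and using Lemma 5.1\,(2) proves the first inequality. For the second, we must bound $\dim\FF(q(m-c_0)L,qmu)/\mathcal G_m$ from below.

Fix $v\in\Sigma$ and \'etale coordinates on $\XX$ at its center, with Hasse derivatives $\partial^{[\gamma]}$. With $\theta=\theta(v)$, put
$$v_\theta(g)=\min_\gamma\big(v(\partial^{[\gamma]}g)+\theta|\gamma|\big).$$
This is a Gauss valuation of the Taylor series, hence a valuation. The ideal $\tau(\mathcal I^c)^{[q]}$ is generated by the $\partial^{[\gamma]}g$ with $g\in\mathcal I^{\lceil cq\rceil}$ and $\gamma\in[0,q)^{n+1}$. Therefore
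$$T(k\beta u)(v)\ge(k\beta/m)\,v_\theta(\mathcal I)-(n+1)\theta,$$
and so $(\beta/m)v_\theta(\mathcal I)<\theta/2$. Let $s$ be a general linear combination of the $t^{a_\alpha}s_\alpha$. Put $e=\lceil q\beta/m\rceil$ and $G=s^e$. For $q\gg0$ and all $v\in\Sigma$, we have $v(G)\ge q\beta u(v)$ and $v_\theta(G)<q\theta/2$.

Let $0\le\lambda_1\le\dots\le\lambda_\rho$ be the values of the elementary divisors of multiplication by $G$ on $F_*\OO\otimes\OO_v$, where $\OO_v$ is the valuation ring. We claim that
$$\lambda_r\le\lambda(v)\qquad\text{for }r=\lceil\rho/2k\rceil.\leqno{(5.2)}$$
Pull-back by $F$ multiplies the $\lambda_i$ by $q$. It turns the map into multiplication by $\sum\partial^{[\gamma]}G\,\xi^\gamma$ on $\OO_v[\xi]/(\xi_1^q,\dots,\xi_{n+1}^q)$. Let $\gamma$ be lexicographically least among the indices computing $v_\theta(G)$. Then $|\gamma|<q/2$. So the set $P$ of those $a\in\mathbb N^{n+1}$ with $a+\gamma\in[0,q)^{n+1}$ has $|P|\ge\rho/2$.

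Consider the minor with columns $\xi^a$ and rows $\xi^{a+\gamma}$, for $a\in P$. In each of its terms the multi-indices sum to $|P|\gamma$. By the choice of $\gamma$, the diagonal term is the only one of least value. The minor thus has value $|P|\,v(\partial^{[\gamma]}G)<|P|q\theta/2$. Hence $\lambda_1+\dots+\lambda_{|P|}\le|P|\theta/2$. Since $r-1\le|P|/k$, this gives (5.2).

By (4.1), $F_*\OO((qc_0+q\beta-em)L)$ is globally generated. Take general sections $b_1,\dots,b_r$ of it, and consider
$$(g_1,\dots,g_r)\longmapsto G\textstyle\sum b_ig_i^q .$$
At each $v\in\Sigma$, the elementary divisors of this map have values $\lambda_1,\dots,\lambda_r$. The map sends $\FF(m'L,(m-\beta)u)^{\oplus r}$ into $\FF(q(m-c_0)L,qmu)$. If the image of $(g_i)$ lies in $\mathcal G_m$, then (5.2) gives $g_i\in\FF(m'L,mu-\lambda)$ for all $i$. So the dimension to be bounded is at least $r$ times the difference of the two codimensions in the statement. Divide by $\rho$ and let $q\to\infty$. \qed

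\medskip
We turn to the estimate with the exact constant $1/2$. Fix a system $\VV\subset H^0(B)[t]$, an integer $C_0\ge n\max\phi_\VV$, and an integer $c<m$ with $cL-R$ very ample. Choose general $x_0,\dots,x_n,y\in\VV$ and $y'\in H^0(cL-R)$, and let $\Delta$ be the Jacobian of the $x_i$. On $\Sigma$ we have
$$v(x_i)=v(y)=\phi_\VV,\qquad v(\Delta)=j_\VV,\qquad v(y')=0.$$
The sections $y,y',\Delta$ are not divisible by $t$, and their divisors are reduced. For $\Delta$, fix a point with $t\ne0$. Vanishing of $\Delta$ there is an irreducible determinantal condition on the $x_i$. The jets $(1,z_1,\dots,z_{n-1},z_1z_n)$ give $\Delta=z_1$. So $\Delta=d\Delta=0$ has codimension at least two, and a dimension count applies. Here we use $n\ge2$.

Let $\psi=v(\mathfrak b)/\ell$ be a potential of level $\ell$. For $z\in\{y,y',\Delta\}$, consider those $s\in H^0(N)[t]$ for which $t^{C_0}s$, restricted to $\{z=0\}$, is integral over $\mathfrak b^{\lfloor m/\ell\rfloor}$. Let $W_z$ be $n!/V$ times the least codimension of this subspace, as $N$ runs through $mL-iB$ $(0\le i\le n)$ and $N_0=(m-c)L+R-nB$.

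\stm{Lemma 5.3} {\em If $\psi\le u$, then
\begin{align*}
W(mL,mu)\ge{}&(m-c)^{n+1}J(u)+(m-c)^n\textstyle\int(cu-j_\VV)\MA(u)\\
&+\tfrac12W_\Delta+W_{y'}+\tfrac{n+1}2W_y .
\end{align*}}

\hd{Proof} By (4.2), the map $g\mapsto(g_{ab}\Delta)$ is an injection
$$\iota:F_*\OO\to\mathcal E:=\textstyle\bigoplus_{a,b}\OO(R-e_aB)$$
whose cokernel $Q$ is killed by $\Delta$. We claim that $Q$ has rank at least $\rho/2$ on each component of $\{\Delta=0\}$. At its generic point some $x_i$ is a unit; set it equal to $1$. Let $\mathbf A$ be the matrix of the monomials $x^at^b$ in a frame of $F_*\OO$. Then $\iota\mathbf A=\Delta\cdot\mathrm{id}$. The pairing $\Tr(gg')$ is perfect, so by (4.2) $\det\iota$ is $\det\mathbf A$ times a regular function. Hence $\Delta^\rho$ divides $(\det\iota)^2$, which proves the claim.

Twist $\iota$ by $(m-c)L$. Then multiply each summand first by $y'$, and afterwards $e_a$ times by $y$. We obtain a chain of inclusions
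$$U_0=H^0(q(m-c)L)[t]\subset U_1\subset\dots\subset H^0(mL)[t]^{\oplus\rho},$$
where $U_1=H^0(\XX,\mathcal E\otimes(m-c)L)$. Put $\FF=\FF(mL,mu)^{\oplus\rho}$. Then
$$\operatorname{codim}\FF=\dim\frac{U_0}{U_0\cap\FF}+\sum_i\dim\frac{U_{i+1}}{U_i+(U_{i+1}\cap\FF)} .$$
If $g\in U_0\cap\FF$, then $v(g_{ab}\Delta)\ge mu-e_a\phi_\VV$ on $\Sigma$. So $v(g)\ge q(mu-j_\VV)$ by (4.2). Lemma 5.1\,(2), with $\phi=j_\VV/c$, bounds the first term and accounts for the first line of the statement.

For $i\ge1$, every entry $s$ of an element of $U_i\cap\FF$ satisfies $v(s)\ge mu-C_0$ on $\Sigma$. So $t^{C_0}s$ is integral over $\mathcal I$, and hence over $\mathfrak b^{\lfloor m/\ell\rfloor}$. Thus, after multiplication by $n!/V$, each of the $\rho$ steps given by $y'$ contributes at least $W_{y'}$. Each of the $\sum_{a,b}e_a$ steps given by $y$ contributes at least $W_y$.

It remains to treat $U_0\subset U_1$. Integrality on $\{\Delta=0\}$ is tested by finitely many discrete valuations $w$ on its components. The image of $\mathcal E\otimes\OO_w$ in the generic fiber of $Q$ is a lattice of rank at least $r=\lceil\rho/2\rceil$. Since $\mathcal E\otimes(nB-R)$ is globally generated, a general map $\Pi:\OO(R-nB)^{\oplus r}\to\mathcal E$ gives part of a basis of each of these lattices. Let $g_1,\dots,g_r\in H^0(N_0)[t]$ satisfy $\Pi(g_1,\dots,g_r)\in U_0+(U_1\cap\FF)$. Passing to $Q$, we find $w(t^{C_0}g_i)\ge\lfloor m/\ell\rfloor w(\mathfrak b)$ for all $i$ and $w$. So this step contributes at least $rW_\Delta$. Divide by $\rho$ and let $q\to\infty$. \qed

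\medskip
Finally, fix $\psi$, $C_0$ and a section $z\in H^0(N_z)[t]$ with reduced divisor, not divisible by $t$. In any characteristic,
$$\liminf_{m\to\infty}m^{-n}W_z\ge J_{N_z}(\psi)+\textstyle\int v(z)\,\MA(\psi).\leqno{(5.3)}$$
To see this, let $D\subset X\times\mathbb P^1$ be the closure of $\{z=0\}$. Let $\tilde D$ be the normalization of its strict transform on the model $(\mathcal X,\mathcal L)$ of $\psi$. Let $\Gamma$ be $a$ times a fiber, with $a$ so large that $\mathcal L+\Gamma$ is semiample. Sections of degree at most $ma$ in $t$ restrict to a space of dimension $m^n(L+\Gamma)^nD/n!+O(m^{n-1})$ on $D$. Those satisfying the integrality condition give sections on $\tilde D$ of $\lfloor m/\ell\rfloor\ell(\mathcal L+\Gamma)$ plus a bounded twist. They span at most $m^n(\mathcal L+\Gamma)^n\tilde D/n!+O(m^{n-1})$ dimensions. The strict transform is the pull-back of $D$ minus $\sum\ord_{E_i}(z)E_i$, and (5.3) follows by subtraction.

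\section{Proof of Main Theorem}

The core of the proof is the following statement, established in Steps 1 to 4.

\medskip\noindent
$(*)$ {\em Let $S$ be integral with generic point $\eta$, and let $\sigma'<\sigma(\eta)$. Then there are a dense open $U\subset S$ and an $m_0$ such that $\sigma_m(s)\ge\sigma'$ for all closed points $s\in U$ and all $m\ge m_0$.}

\hd{Step $1$} Suppose that $(*)$ fails. We may take $S$ affine; its coordinate ring is countable. So there are closed points $s_i$ and integers $m_i\to\infty$ with $\sigma_{m_i}(s_i)<\sigma'$, such that each nonzero function on $S$ vanishes at $s_i$ for only finitely many $i$. The geometric fiber $X_i$ is defined over a field $\Bbbk_i$ of positive characteristic.

Fix a large integer $\Lambda$. Choose weights on $H^0(X_i,m_iL)$ with $2\Ch<\sigma'J$, rescale them so that $J=\Lambda$, and round them down to integers. The resulting potentials $u_i$ satisfy
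$$\Lambda-1/m_i\le J(u_i)\le\Lambda,\qquad2\Ch\le\sigma'\Lambda+2.\leqno{(6.1)}$$
We often drop the index $i$.

Fix a nonprincipal ultrafilter. Limits in $i$ and the words ``almost all'' refer to it. The ultraproduct $\Bbbk^*$ of the $\Bbbk_i$ is algebraically closed and contains the coordinate ring of $S$. Let $X^*$ be the fiber over $\Bbbk^*$, so that $\sigma(X^*,L)=\sigma(\eta)$. Sections on the $X_i$ of a fixed line bundle, of bounded degree in $t$, define a section on $X^*$.

Conversely, finitely many data on $X^*$ are defined over a finitely generated subring of $\Bbbk^*$. This ring maps to almost all $\Bbbk_i$, and whatever holds on a dense open subset of its spectrum holds for almost all $i$. This applies to reducedness, normalized blow-ups and intersection numbers. It also applies to the whole function $e\mapsto h^0(e\mathcal N+\mathcal N')$ for semiample $\mathcal N$, by generic freeness of the finitely generated modules $\bigoplus_eH^j(e\mathcal N+\mathcal N')$. So Riemann-Roch estimates for fixed data on $X^*$, such as (5.3), hold on the $X_i$ with $m=m_i$.

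\hd{Step $2$} We approximate the $u_i$ by potentials on $X^*$. Fix $k>2n+2$, and put $\beta=k^2$ and $\ell=k\beta+c_0$. On $X_i$, the function $\psi_k=T(k\beta u)/\ell$ is a potential of level $\ell$, and $\psi_k\le u$.

If its ideal lies in $(\mathfrak m_x,t^a)$ for a point $x\in X_i$, then monotonicity of $J$ gives $a\le(n+1)V\ell^{n+1}\Lambda$. So this ideal contains a power of $t$ which is bounded independently of $i$. The $\psi_k$ on the $X_i$ therefore define a potential $\psi_k$ on $X^*$. We claim that
$$J(\psi_k)\to\Lambda\qquad\text{as }k\to\infty.\leqno{(6.2)}$$

In the notation of Lemma 5.2, we have $\lambda/\beta\le(1+\varepsilon_k)\psi_k+\varepsilon_k$, where $\varepsilon_k\to0$. Write
$$(m-\beta)u=\Big(1-\frac\beta m\Big)(mu-\lambda)+\frac\beta m\cdot\frac{(m-\beta)\lambda}\beta .$$
By Lemma 5.1\,(1), the numerator in Lemma 5.2 is at least
$$\frac\beta{m-\beta}\Big(W(m'L,(m-\beta)u)-W(m'L,m\lambda/\beta)\Big)-2m^n$$
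for large $m$. The first $W$ here is at least $m^{n+1}(\Lambda-o(1))$, by the first part of Lemma 5.2. By monotonicity and Riemann-Roch for the fixed potential $\psi_k$, the second is at most
$$m^{n+1}\big((1+\varepsilon_k)^{n+1}J(\psi_k)+\varepsilon_k+o(1)\big).$$
On the other hand, (5.1) and (6.1) give $W(mL,mu)-(m-c_0)^{n+1}J(u)\le Cm^n$, with $C$ independent of $k$. Lemma 5.2 thus yields
$$\frac k2\Big(\Lambda-(1+\varepsilon_k)^{n+1}J(\psi_k)-\varepsilon_k\Big)\le C+1.$$
Since $J(\psi_k)\le\Lambda$, this proves (6.2).

By (a), $\lim_i\delta(u_i,\psi_k)\to0$ as $k\to\infty$. Hence $(\psi_k)$ is $\delta$-Cauchy on $X^*$. By (b), for each potential $\chi$ on $X^*$ and each line bundle $N$ used below, we may put
\begin{align*}
\mu(\chi)&=\lim_k\textstyle\int\chi\,\MA(\psi_k)=\lim_i\int\chi\,\MA(u_i),\\
\bar J_N&=\lim_kJ_N(\psi_k)=\lim_iJ_N(u_i).
\end{align*}

\hd{Step $3$} Let $\VV$ be a system on $X^*$. It induces systems on almost all $X_i$. There we choose $y,y',\Delta$ as in Section 5, and these define sections on $X^*$. Apply Lemma 5.3 with $\psi=\psi_k$. Use (2.1), (5.3) and the inequalities $v(\Delta)\ge j_\VV$, $v(y)\ge\phi_\VV$, $v(y')\ge0$. Taking the limit first in $i$ and then in $k$, we obtain
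\begin{align*}
\lim_i\frac{W(mL,mu)-m^{n+1}J(u)}{m^n}\ge{}&-c\bar J_L-\mu(j_\VV)+\tfrac12\big(\bar J_R+\mu(j_\VV)\big)\\
&+(c\bar J_L-\bar J_R)+\tfrac{n+1}2\big(\bar J_B+\mu(\phi_\VV)\big)\\
={}&\tfrac12\big(\mu(f_\VV)-\bar J_K\big).
\end{align*}
By (5.1) and (6.1), the left-hand side is at most $\frac12(\sigma'\Lambda+2+\bar S\Lambda)$. Hence, for every system $\VV$,
$$\mu(f_\VV)\le\Theta-1,\qquad\text{where }\Theta:=\sigma'\Lambda+\bar S\Lambda+\bar J_K+3 .$$
Taking $f_\VV=0$ shows that $\Theta\ge1$. Also $\Theta\le C'\Lambda$, with $C'$ independent of $\Lambda$.

\hd{Step $4$} Proposition 4.3, applied on $X^*$, gives potentials $\psi'_k$. By (b), $J(\psi'_k)\to\Lambda$ and $J_K(\psi_k')\to\bar J_K$. Therefore
$$\sigma(\eta)\Lambda\le\limsup M(\psi'_k)\le\Theta+C_n\sqrt\Theta-\bar J_K-\bar S\Lambda\le\sigma'\Lambda+3+C_n\sqrt{C'\Lambda}.$$
For large $\Lambda$ this contradicts $\sigma'<\sigma(\eta)$. Thus $(*)$ holds.

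\hd{Step $5$} Every point of $U$ specializes to a closed point of $U$. So by Remark 3.2\,(3), the conclusion of $(*)$ holds at all points of $U$. Apply this to the closure of an arbitrary point $s$. Together with Remark 3.2\,(1), it gives $\sigma(s)=\liminf\sigma_m(s)$. In particular, $\sigma$ does not increase under specialization.

For integral $S$, take $\sigma'=\sigma(\eta)-\varepsilon$. On $U$ we then have
$$\sigma_m\ge\sigma(\eta)-\varepsilon\ge\sigma-\varepsilon\quad(m\ge m_0),\qquad\sigma\ge\sigma(\eta)-\varepsilon.$$
The first inequality gives (1) by Noetherian induction. By the second, each set $\{\sigma>c\}$ contains a dense open subset of the closure of each of its points. It is also stable under generization, and hence open. This proves (2). \qed

\hd{Proof of the corollaries} Corollary B and the openness in Corollary A are immediate from (2).

Let $\mathcal K$ be a quasi-compact open substack of uniformly K-stable manifolds, polarizations being sections of the relative Picard scheme. We may fix the Hilbert polynomial. The open sets $\{\sigma>1/j\}$ exhaust $\mathcal K$, so $\sigma$ has a positive lower bound on it. By (1), a single $m$ makes every $(X,mL)$ in $\mathcal K$ Chow-stable.

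The Chow form thus defines a morphism $\mathcal K\to[P^s/\mathrm{PGL}]$, where $P^s$ is the stable locus in the projective space of Chow forms over $\mathbb Z$. This morphism is representable and separated, because the Hilbert and Picard schemes are separated. It is quasi-finite, because the Chow form determines the embedded variety and $mL$ has finitely many $m$-th roots.

The target is separated, has finite stabilizers, and has a coarse space $Y$ which is quasi-projective over $\mathbb Z$ (\cite{S}, \cite{Al}). Hence $\mathcal K$ is separated with finite inertia, and it has a separated coarse space by \cite{KM}. That space is quasi-finite over $Y$. By Zariski's main theorem it is a quasi-projective scheme. \qed

\begin{thebibliography}{99}
\bibitem{Al} J. Alper: Adequate moduli spaces and geometrically reductive group schemes, Algebr. Geom. 1 (2014).
\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu: Regularity of weak minimizers of the K-energy and applications to properness and K-stability, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
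\bibitem{BMS} M. Blickle, M. Musta\c t\u a and K. Smith: Discreteness and rationality of $F$-thresholds, Michigan Math. J. 57 (2008).
\bibitem{BS} M. Blickle and K. Schwede: $p^{-1}$-linear maps in algebra and geometry, in Commutative Algebra, Springer, 2013.
\bibitem{BL} H. Blum and Y. Liu: Openness of uniform K-stability in families of $\mathbb Q$-Fano varieties, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson: Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).
\bibitem{BJ} S. Boucksom and M. Jonsson: Global pluripotential theory over a trivially valued field, Ann. Fac. Sci. Toulouse Math. 31 (2022).
\bibitem{BJ2} S. Boucksom and M. Jonsson: On the Yau-Tian-Donaldson conjecture, preprint, 2025.
\bibitem{dFM} T. de Fernex and M. Musta\c t\u a: Limits of log canonical thresholds, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
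\bibitem{D} S. K. Donaldson: Scalar curvature and projective embeddings, I, J. Differential Geom. 59 (2001).
\bibitem{ELSV} L. Ein, R. Lazarsfeld, K. Smith and D. Varolin: Jumping coefficients of multiplier ideals, Duke Math. J. 123 (2004).
\bibitem{G} D. Gieseker: Global moduli for surfaces of general type, Invent. Math. 43 (1977).
\bibitem{HT} N. Hara and S. Takagi: On a generalization of test ideals, Nagoya Math. J. 175 (2004).
\bibitem{HY} N. Hara and K. Yoshida: A generalization of tight closure and multiplier ideals, Trans. Amer. Math. Soc. 355 (2003).
\bibitem{JM} M. Jonsson and M. Musta\c t\u a: Valuations and asymptotic invariants for sequences of ideals, Ann. Inst. Fourier 62 (2012).
\bibitem{KM} S. Keel and S. Mori: Quotients by groupoids, Ann. of Math. 145 (1997).
\bibitem{La} R. Lazarsfeld: Positivity in algebraic geometry II, Springer, 2004.
\bibitem{Li} Z. Li: Chow stability of polarized K3 surfaces with ADE singularities, arXiv:2611.17901.
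\bibitem{MS} L. Ma and I. Smirnov: Lech-Mumford constant and stability of local rings, arXiv:2508.19893.
\bibitem{MN} T. Mabuchi and Y. Nitta: Strong K-stability and asymptotic Chow-stability, arXiv:1307.1959.
\bibitem{Mu} D. Mumford: Stability of projective varieties, Enseign. Math. 23 (1977).
\bibitem{Mus} M. Musta\c t\u a: The non-nef locus in positive characteristic, in A celebration of algebraic geometry, Clay Math. Proc. 18 (2013).
\bibitem{S} C. S. Seshadri: Geometric reductivity over arbitrary base, Adv. Math. 26 (1977).
\bibitem{Tr} A. Trusiani: A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
\bibitem{V} E. Viehweg: Quasi-projective moduli for polarized manifolds, Springer, 1995.
\end{thebibliography}
\end{document}
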